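\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\co}{\operatorname{co}}
\newcommand{\eps}{\varepsilon}

\title{Dimension-free linear stability of the\\ Brunn--Minkowski inequality for two arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A,B\subset\R^n$ be measurable sets of volume one with $|\frac{A+B}{2}|\le 1+\delta$. We prove the following, with an absolute constant $C$ and with no smallness assumption on $\delta$.\\
(1) Each of $A$ and $B$ is within $C\delta$ of a convex set, in symmetric difference.\\
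(2) Up to translation, $A$ and $B$ are within $C\sqrt{n\delta}$ of the same convex set.\\
Both bounds have the optimal order in $\delta$ and $n$ simultaneously. The first also holds for the Pr\'ekopa--Leindler inequality. The main tool is a Pl\"unnecke inequality in $\R^n$ that is normalized by Brunn--Minkowski and loses nothing with the dimension.
\end{abstract}

\section{Introduction}

For measurable sets $A,B\subset\R^n$ of equal volume and $t\in(0,1)$, the Brunn--Minkowski inequality gives $|tA+(1-t)B|\ge|A|$. Equality forces $A$ and $B$ to be translates of one convex set, up to null sets. The stability problem asks how much of this survives when equality only nearly holds. In each fixed dimension it was settled by Figalli, van Hintum, and Tiba.

\begin{thm}[\cite{FvHT23}]\label{thm:FvHT}
For $n\in\mathbb N$ and $t\in(0,1/2]$ there are $c_n,c_{n,t},d_{n,t}>0$ such that the following holds. If $|A|=|B|$ and $|tA+(1-t)B|\le(1+\delta)|A|$ with $\delta<d_{n,t}$, then
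$$|\co(A)\setminus A|+|\co(B)\setminus B|\le c_{n,t}\,\delta|A|.$$
Moreover, after a translation there is a convex set $K\supset A\cup B$ with $|K\setminus A|\le c_n\sqrt{\delta/t}\,|A|$.
\end{thm}

In \cite{FvHT24} the same authors gave a second route, by optimal transport, from the linear estimate to the quadratic one. The exponents of $\delta$ in Theorem~\ref{thm:FvHT} are sharp, but the theorem says little in high dimension: the proof gives $c_{n,t}=t^{-O(n^8)}$, and $d_{n,t}$ must be exponentially small. The latter is caused by the convex hull. Adding one distant point to the unit cube $A=B$ increases $|\frac{A+B}2|$ by only $2^{-n}$, while the hull becomes arbitrarily large.

We show that, for $t=1/2$, the dimension disappears from the linear estimate once closeness is measured by symmetric difference.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that the following holds for all $n\in\mathbb N$ and $\delta>0$. Let $A,B\subset\R^n$ be measurable, with $0<|A|=|B|<\infty$ and
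\begin{equation}\label{eq:hyp}
\Big|\frac{A+B}2\Big|\le(1+\delta)|A|.
\end{equation}
Then there are convex bodies $K,L\subset\R^n$ such that
$$|A\triangle K|+|B\triangle L|\le C\delta|A|\qquad\text{and}\qquad\Big|\frac{K+L}2\Big|\le(1+C\delta)|A|.$$
\end{thm}

The second conclusion says that $K$ and $L$ are again nearly extremal. Questions about nearly extremal pairs of measurable sets are thus reduced to convex bodies at the cost of an absolute constant. In this way we determine the order of the constant in the quadratic estimate.

\begin{thm}\label{thm:quad}
There is an absolute constant $C$ such that, under the assumptions of Theorem~\ref{thm:main}, there are a convex body $K$ and $x\in\R^n$ with
$$|A\triangle K|+|(B+x)\triangle K|\le C\sqrt{n\delta}\,|A|.$$
\end{thm}

Both theorems are optimal up to the value of $C$. For the first, let $A=B$ be the unit cube with a central slab of width $\delta$ removed. For the second, let $n=2m$ and
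$$A=[0,e^{\tau}]^m\times[0,e^{-\tau}]^m,\qquad B=[0,e^{-\tau}]^m\times[0,e^{\tau}]^m,\qquad 0<\tau\le1/n.$$
Then $1+\delta=(\cosh\tau)^n$ and $|A\triangle(B+x)|\ge2(1-e^{-n\tau})\ge c\sqrt{n\delta}$ for every $x$. For odd $n\geq 3$, multiply by $[0,1]$. The example also shows why Theorem~\ref{thm:main} needs two bodies: $\delta$ can be of order $1/n$ while no translate of $B$ is close to $A$.

Since Theorem~\ref{thm:main} is dimension-free, it passes to functions.

\begin{cor}\label{cor:PL}
There is an absolute constant $C$ such that the following holds. Let $f,g,h\colon\R^n\to[0,\infty)$ be integrable, with $h(\frac{x+y}2)\ge\sqrt{f(x)g(y)}$ for all $x,y$. If $\int f=\int g=1$ and $\int h\le1+\delta$ with $\delta>0$, then there are log-concave functions $f_0,g_0$ with
$$\|f-f_0\|_{L^1}+\|g-g_0\|_{L^1}\le C\delta.$$
\end{cor}

The proofs rest on a Pl\"unnecke inequality, which we state separately. The classical inequality applied to $|A+A|\le2^n\kappa|A|$ bounds the volume of the $m$-fold Minkowski average of $A$ by $(2^m/m)^n\kappa^m|A|$. For large subsets the exponential factor can be removed.

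\begin{thm}\label{thm:plunnecke}
Let $A,B\subset\R^n$ be compact, with $|A|=|B|>0$ and $|\frac{A+B}2|\le\kappa|A|$, and let $\Lambda>\kappa$. There are Borel sets $A'\subset A$ and $B'\subset B$ with $|A'|=|B'|\ge\frac{\Lambda-\kappa}{\Lambda-1}|A|$ such that $S=\frac{A'+B'}2$ satisfies
$$\Big|\tfrac1k(\underbrace{S+\dots+S}_{k})\Big|\le\Lambda^{2k-1}|A'|\qquad\text{for every power of two }k.$$
\end{thm}

All these results concern the weight $t=1/2$. We use in an essential way that $(A,B)$ and $(B,A)$ have the same midpoint set, and we do not know how to treat other weights with a constant independent of $n$. The constant in Theorem~\ref{thm:main} is not explicit, because one lemma uses compactness in dimension at most four.

For general sets, stability was first proved qualitatively by Christ \cite{Christ} and then quantitatively by Figalli and Jerison \cite{FJ}. Van Hintum, Spink, and Tiba \cite{vHST} obtained the linear estimate for $A=B$, with a dimensional constant. Sharp exponents for the Pr\'ekopa--Leindler inequality are due to Figalli, van Hintum, and Tiba \cite{FvHT25}. Machado and Ramos \cite{MR} gave a second proof, with a constant $e^{Cn}$ when one of the functions is log-concave.

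The role of the dimension has mostly been studied for convex bodies. Eldan and Klartag \cite{EK} asked for stability estimates that do not deteriorate with $n$, and related them to the thin-shell problem. Figalli, Maggi, and Pratelli \cite{FMP09,FMP10} proved the quadratic estimate with a polynomial constant, which was improved by Segal \cite{Segal} and by Kolesnikov and Milman \cite{KM}. Combined with the recent solution of the Kannan--Lov\'asz--Simonovits conjecture (see \cite{BKL}), their work gives $n^2\sqrt\delta$ in our normalization. The order $\sqrt{n\delta}$ is the one predicted by Dar's conjecture \cite{Dar,Segal}. We deduce it for convex bodies from the centered logarithmic Minkowski inequality of Liu, Sun, and Xiong \cite{LSX}, which builds on \cite{OpenAI}. The deduction follows the link between local $L^p$ inequalities and stability found in \cite{KM}. Only Theorem~\ref{thm:quad} depends on \cite{LSX}.

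\subsection{Notation and conventions}

The letters $c,C$ denote positive absolute constants that may change from line to line. We write $|\cdot|$ for outer Lebesgue measure in the ambient dimension, $\co(X)$ for the convex hull, and $\overline X$ for the closure. A convex body is a compact convex set with nonempty interior.

We use freely the Pr\'ekopa--Leindler inequality: if $h(\frac{x+y}2)\ge\sqrt{f(x)g(y)}$ for all $x,y$, then $\int h\ge(\int f\int g)^{1/2}$. We also use its consequence that marginals and convolutions of log-concave functions are log-concave. Standard facts on convex bodies are in \cite{Schneider}.

\subsection{Overview of the proof}

A dimension-free statement can be applied to the Cartesian powers $A^N$ and $B^N$. Taking $N$ of order $1/\delta$ reduces Theorem~\ref{thm:main} to a much weaker assertion: if $\delta$ is below an absolute threshold, then half of $A$ and half of $B$ have a midpoint set whose convex hull has volume at most $4|A|$.

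To prove this we pass to subsets that are extremal in the sense of Petridis' proof of Pl\"unnecke's inequality \cite{Petridis}. Such subsets satisfy a \emph{reverse} Pr\'ekopa--Leindler inequality, whose constant we call their load. The key observation is that the load is submultiplicative under products and does not increase under projections. It is therefore submultiplicative under Minkowski sums. Adding the pair $(A,B)$ to the pair $(B,A)$ gives a pair of equal sets $(D,D)$, where $D$ is essentially $A+B$. So $D$ is almost closed under taking averages of two or four points.

It remains to show that $D$ fills most of $F=\co(D)$. We measure the holes $F\setminus D$ against all log-convex weights on $F$ at once, and call their largest relative mass $\eps$. Write a random point of $F$ as a uniformly random average of four points of $F$. Since convolutions are log-concave, each of the four has a log-convex density given the other three. Hence two of them are holes with probability $O(\eps^2)$. On the other hand, if the average is a hole, then typically at least one of the four is a hole, and a localization argument shows that it cannot almost always be exactly one. So $\eps\le C\eps^2$ up to a small error, and $\eps$ is either small or bounded below. Deforming $D$ continuously to $F$ excludes the second option. Deformation arguments of this kind are used for other inequalities in \cite{DEFFL,AF}.

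\subsection{Outline of the proof of Theorem~\ref{thm:main}}

\begin{enumerate}
\setcounter{enumi}{-1}
\item Reduce to a threshold statement by taking Cartesian powers (Proposition~\ref{prop:reduction}).
\item Pass to large subsets whose load is close to $1$ (Proposition~\ref{prop:trim}).
\item Show that loads are submultiplicative under sums (Proposition~\ref{prop:sum}). This gives an open set $D$, essentially the midpoint set, with $(D,D)$ of load close to $1$.
\item The same load bound holds for every $D_s=(1-s)D+s\co(D)$. Deduce that the hole density of $D_s$ satisfies a quadratic inequality (Proposition~\ref{prop:improve}).
\item The hole density is continuous in $s$ and vanishes for $s$ near $1$ (Lemma~\ref{lem:cont}). So it is small for all $s$, and $|\co(D)|\le2|\overline D|$ (Proposition~\ref{prop:threshold}).
\end{enumerate}

\section{Initial reduction}

\subsection{Setup}

\begin{defn}
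A triple $(u,v,\sigma)$ of bounded nonnegative functions on $\R^n$ is \emph{compatible} if $u$ and $v$ are Borel, $\sigma$ is log-concave with bounded support, and
$$u(x)v(y)\le\sigma\Big(\frac{x+y}2\Big)\qquad\text{for all }x,y\in\R^n.$$
For compact $A,B\subset\R^n$, let $\Theta(A,B)$ be the least constant such that
$$\int_Au\int_Bv\le\Theta(A,B)\int\sigma\qquad\text{for every compatible triple.}$$
\end{defn}

Pr\'ekopa--Leindler gives $\|u\|_2\|v\|_2\le\int\sigma$, so $\Theta(A,B)\le\sqrt{|A||B|}$ by Cauchy--Schwarz.

\subsection{Proposition}

\begin{prop}\label{prop:reduction}
Suppose there is $\delta_0\in(0,1)$ with the following property. In every dimension, if $A,B$ are compact, $|A|=|B|=1$ and $|\frac{A+B}2|\le1+\delta_0$, then there are Borel sets $A'\subset A$ and $B'\subset B$ with
$$|A'|,|B'|\ge\frac12\qquad\text{and}\qquad\Big|\co\Big(\frac{A'+B'}2\Big)\Big|\le4.$$
Then Theorem~\ref{thm:main} holds, with $C$ depending only on $\delta_0$.
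\end{prop}

\subsection{Lemmas}

\begin{lem}\label{lem:tensor}
For compact sets, $\Theta(A_1\times A_2,B_1\times B_2)\le\Theta(A_1,B_1)\,\Theta(A_2,B_2)$.
\end{lem}

\begin{proof}
Let $(u,v,\sigma)$ be compatible on the product space, and put
$$\bar u(x_2)=\int_{A_1}u(x_1,x_2)\,dx_1,\quad \bar v(y_2)=\int_{B_1}v(y_1,y_2)\,dy_1,\quad\bar\sigma(z_2)=\int\sigma(z_1,z_2)\,dz_1.$$
For all $x_2,y_2$, the slices $u(\cdot,x_2)$, $v(\cdot,y_2)$, $\sigma(\cdot,\frac{x_2+y_2}2)$ are compatible. Hence
$$\bar u(x_2)\bar v(y_2)\le\Theta(A_1,B_1)\,\bar\sigma\Big(\frac{x_2+y_2}2\Big).$$
As $\bar\sigma$ is log-concave, $(\bar u,\bar v,\Theta(A_1,B_1)\bar\sigma)$ is compatible. Now apply the definition of $\Theta(A_2,B_2)$.
\end{proof}

\begin{lem}\label{lem:extract}
Let $A,B$ be compact, with $|A|=|B|=1$ and $|\frac{A+B}2|\le1+\delta$. If $\Theta(A,B)>1-\eps$ with $0<\eps\le1/16$, then there are convex bodies $K,L$ with
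$$|A\triangle K|\le8\eps,\qquad|B\triangle L|\le8\eps,\qquad\Big|\frac{K+L}2\Big|\le1+5\delta+8\eps.$$
\end{lem}

\begin{proof}
Take a compatible triple with $\int\sigma=1$ and $\int_Au\int_Bv\ge1-\eps$. Replace $v$ by the larger function
$$y\mapsto\inf\Big\{\sigma\Big(\frac{x+y}2\Big)\Big/u(x):u(x)>0\Big\},$$
and then enlarge $u$ in the same way. The inequality $u(x)v(y)\le\sigma(\frac{x+y}2)$ persists, and now $u,v$ are log-concave with bounded support. Multiplying them by reciprocal constants, we may assume $\|u\|_2=\|v\|_2\le1$. Then $\int_Au$ and $\int_Bv$ are at most $1$, so both are at least $1-\eps$. Therefore
$$\int(u-\mathbf 1_A)^2\le2\eps,\qquad\int(v-\mathbf 1_B)^2\le2\eps.$$
Let $K$ and $L$ be the closures of the convex sets $\{u\ge1/2\}$ and $\{v\ge1/2\}$. The first two estimates follow.

Put $M=\frac{A+B}2$. Pr\'ekopa--Leindler for $u\mathbf 1_A$, $v\mathbf 1_B$, $\sqrt\sigma\,\mathbf 1_M$ gives $\int_M\sqrt\sigma\ge1-\eps$. Hence $\int(\sqrt\sigma-\mathbf 1_M)^2\le\delta+2\eps$, and the convex set $\{\sqrt\sigma\ge1/2\}$ has volume at most $|M|+4(\delta+2\eps)$. Its closure contains $\frac{K+L}2$.
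\end{proof}

\subsection{Proof of Proposition~\ref{prop:reduction}}

\begin{proof}
Normalize $|A|=|B|=1$. We may assume that $\delta$ is small in terms of $\delta_0$, since otherwise we can take $K=L$ to be a ball of volume one. We may also assume that $A$ and $B$ are compact. Indeed, passing to compact subsets of volume $1-\delta$ and rescaling replaces $\delta$ by at most $4\delta$.

Let $N=\lfloor\delta_0/(2\delta)\rfloor\ge\delta_0/(4\delta)$. The sets $A^N,B^N\subset\R^{nN}$ have volume one, and their midpoint set has volume at most $(1+\delta)^N\le1+\delta_0$. Let $A'\subset A^N$ and $B'\subset B^N$ be given by the hypothesis. The indicators of $A'$, $B'$ and $\co(\frac{A'+B'}2)$ form a compatible triple, so $\Theta(A^N,B^N)\ge1/16$. By Lemma~\ref{lem:tensor},
$$\Theta(A,B)\ge16^{-1/N}>1-\frac3N\ge1-\frac{12\delta}{\delta_0}.$$
Lemma~\ref{lem:extract} completes the proof.
\end{proof}

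\section{Intermediate propositions}

Call a set \emph{admissible} if it is bounded, $\sigma$-compact, and of positive measure. Sums and products of admissible sets are admissible.

\begin{defn}\label{def:load}
A pair $(A,B)$ of admissible subsets of $\R^n$ has \emph{load at most $\Lambda$} if the following holds. Whenever $p\colon A\to(0,\infty]$, $q\colon B\to(0,\infty]$ and $r\colon\frac{A+B}2\to[0,\infty]$ are Borel and satisfy
\begin{equation}\label{eq:rpq}
r\Big(\frac{a+b}2\Big)\le\sqrt{p(a)q(b)}\qquad\text{for all }a\in A,\ b\in B,
\end{equation}
we have
$$\int_{\frac{A+B}2}r\le\Lambda\Big(\int_Ap\int_Bq\Big)^{1/2}.$$
\end{defn}

Both inequalities here are opposite to those of Pr\'ekopa--Leindler. Constant functions give $|\frac{A+B}2|\le\Lambda\sqrt{|A||B|}$.

The \emph{essential sum} of admissible sets $X,Y$ is
$$X\oplus Y=\{z:|X\cap(z-Y)|>0\}=\{\mathbf 1_X*\mathbf 1_Y>0\}.$$
It is a nonempty open subset of $X+Y$, and $X\oplus Y=Y\oplus X$. It contains $x+y$ whenever $x$ and $y$ are density points of $X$ and $Y$. In particular it equals $X+Y$ if both sets are open.

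\begin{defn}
Let $F$ be a nonempty bounded open convex set. A \emph{weight} on $F$ is an integrable function $w\colon F\to(0,\infty)$ such that $\log w$ is convex. The \emph{hole density} of an open set $E\subset F$ is
$$\eps_F(E)=\sup_w\frac{\int_{F\setminus E}w}{\int_Fw},$$
where the supremum is over all weights on $F$.
\end{defn}

\subsection{Propositions}

\begin{prop}\label{prop:trim}
Let $A,B$ be compact, with $|A|=|B|=1$ and $|\frac{A+B}2|\le\kappa<\Lambda$. There are compact sets $A_0\subset A$ and $B_0\subset B$ with $|A_0|=|B_0|\ge\frac{\Lambda-\kappa}{\Lambda-1}$ such that $(A_0,B_0)$ has load at most $\Lambda$.
\end{prop}

\begin{prop}\label{prop:sum}
If the pairs $(A,B)$ and $(A',B')$ in $\R^n$ have loads at most $\Lambda$ and $\Lambda'$, then $(A\oplus A',B\oplus B')$ has load at most $\Lambda\Lambda'$.
\end{prop}

\begin{prop}\label{prop:improve}
There is an absolute constant $C_0\ge1$ such that the following holds. Let $F\subset\R^n$ be bounded, open and convex, and let $E\subset F$ be open. If $(E,E)$ has load at most $1+\eta$ with $0\le\eta\le1$, then
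$$\eps_F(E)\le C_0\big(\eps_F(E)^2+\eta\big).$$
\end{prop}

\begin{prop}\label{prop:threshold}
There is an absolute constant $\eta_0\in(0,1)$ such that the following holds. If $D\subset\R^n$ is bounded and open, and $(D,D)$ has load at most $1+\eta_0$, then $|\co(D)|\le2|\overline D|$.
\end{prop}

The last proposition is needed only for Theorem~\ref{thm:quad}.

\begin{prop}\label{prop:convex}
Let $K,L\subset\R^n$ be convex bodies of volume one with $|\frac{K+L}2|\le1+\delta$. Then $|K\triangle(L+x)|\le C\sqrt{n\delta}$ for some $x\in\R^n$.
\end{prop}

\subsection{Auxiliary lemmas}

\begin{lem}\label{lem:basic}
Let $(A,B)$ have load at most $\Lambda$.
\begin{enumerate}
\item The pair $(B,A)$ has load at most $\Lambda$. So does $(TA,TB)$ for every invertible linear map $T$, and so does any pair of admissible subsets of $A$ and $B$ of full measure.
\item If $(A',B')$ has load at most $\Lambda'$, then $(A\times A',B\times B')$ has load at most $\Lambda\Lambda'$.
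\end{enumerate}
Moreover, $(F,F)$ has load at most $1$ for every admissible convex set $F$.
\end{lem}

For $A\subset\R^d\times\R$, write $A_x=\{s:(x,s)\in A\}$ and $\pi A=\{x\in\R^d:|A_x|>0\}$.

\begin{lem}\label{lem:shadow}
If the pair $(A,B)$ in $\R^d\times\R$ has load at most $\Lambda$, then so does $(\pi A,\pi B)$.
\end{lem}

The next lemma is a robust form of the fact that a convex set cannot be partitioned into three large pieces whose complements are all convex.

\begin{lem}\label{lem:three}
There is an absolute constant $c_0>0$ such that the following holds in every dimension. Let $\mu$ be the uniform probability measure on a bounded open convex set $\Omega$. Let $U_1,U_2,U_3\subset\Omega$ be open, with $U_1\cap U_2\cap U_3=\emptyset$ and $\mu(U_i)\le3/4$ for each $i$. Put
$$N=\{x\in\Omega:x\text{ lies in at most one }U_i\}\ \cup\ \bigcup_{i=1}^3\Big(\frac{U_i+U_i}2\setminus U_i\Big).$$
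Then $\mu(N)\ge c_0$.
\end{lem}

\begin{lem}\label{lem:cont}
Let $D\subset\R^n$ be nonempty, bounded and open. Put $F=\co(D)$ and $D_s=(1-s)D+sF$. Then $s\mapsto\eps_F(D_s)$ is continuous on $(0,1)$ and vanishes for $s\ge\frac n{n+1}$.
\end{lem}

We also use two known results. The first is the case of equal sets of Christ's theorem, and we need it only for $d\le4$.

\begin{thm}[Christ \cite{Christ}]\label{thm:christ}
Fix $d$. If $X_j\subset\R^d$ are measurable sets of finite positive measure with $|\frac{X_j+X_j}2|/|X_j|\to1$, then $|\co(X_j)|/|X_j|\to1$.
\end{thm}

In the second, $h_K$ is the support function of $K$ and $S_K$ is its surface area measure.

\begin{thm}[{Liu, Sun, and Xiong \cite[Theorem 1.2]{LSX}}]\label{thm:LSX}
Let $n\ge2$, and let $K,L\subset\R^n$ be convex bodies with centroids at the origin. Then
$$\frac1{|K|}\int_{S^{n-1}}h_K\log\frac{h_L}{h_K}\,dS_K\ge\log\frac{|L|}{|K|}.$$
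\end{thm}

\subsection{Proofs of propositions}

\subsubsection{Proof of Proposition~\ref{prop:trim}}

\begin{proof}
Call a pair of compact sets of equal volume, possibly empty, \emph{balanced}. For such a pair put
$$\Phi(X,Y)=\Big|\frac{X+Y}2\Big|-\Lambda|X|.$$
Let $(X_1,Y_1)=(A,B)$. Given $(X_j,Y_j)$, choose a balanced subpair $(X_{j+1},Y_{j+1})$ on which $\Phi$ is within $1/j$ of its infimum over all balanced subpairs of $(X_j,Y_j)$. Let $A_0=\bigcap X_j$ and $B_0=\bigcap Y_j$. This pair is balanced, and $\Phi(A_0,B_0)\le\liminf_j\Phi(X_j,Y_j)$. Consequently $\Phi(A_0,B_0)\le\Phi(A,B)$, and
\begin{equation}\label{eq:minimal}
\Phi(A_0,B_0)\le\Phi(X,Y)\qquad\text{for every balanced subpair $(X,Y)$ of $(A_0,B_0)$.}
\end{equation}
Write $m=|A_0|$ and $M=\frac{A_0+B_0}2$. By Brunn--Minkowski, $(1-\Lambda)m\le\Phi(A_0,B_0)\le\kappa-\Lambda$, which is the required bound on $m$. The empty pair in \eqref{eq:minimal} gives $|M|\le\Lambda m$.

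Let $p,q,r$ satisfy \eqref{eq:rpq} for $(A_0,B_0)$, with $p$ and $q$ integrable. Let $p^*,q^*,r^*$ be their decreasing rearrangements, so that $p^*(u)=\inf\{s\geq0:|\{p>s\}|\le u\}$. Fix $0<u<u'<m$. The sets $\{p\le p^*(u)\}$ and $\{q\le q^*(u)\}$ have measure at least $m-u$, so they contain compact sets $X$ and $Y$ of measure exactly $m-u'$. On $\frac{X+Y}2$ we have $r\le\sqrt{p^*(u)q^*(u)}$, and \eqref{eq:minimal} gives
$$\Big|M\setminus\frac{X+Y}2\Big|\le\Lambda u'.$$
Letting $u'\downarrow u$, we obtain $r^*(\Lambda u)\le\sqrt{p^*(u)q^*(u)}$. Since $|M|\le\Lambda m$,
$$\int_Mr=\Lambda\int_0^mr^*(\Lambda u)\,du\le\Lambda\int_0^m\sqrt{p^*q^*}\le\Lambda\Big(\int_{A_0}p\int_{B_0}q\Big)^{1/2}.\qedhere$$
\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:sum}}

\begin{proof}
Let $T(x,x')=(x+x',x)$. By Lemma~\ref{lem:basic}, the pair $(T(A\times A'),T(B\times B'))$ has load at most $\Lambda\Lambda'$. Apply Lemma~\ref{lem:shadow} $n$ times, to remove the last $n$ coordinates. By Fubini's theorem, $\pi^nT(A\times A')$ is the set of $z$ for which $\{x\in A:z-x\in A'\}$ has positive measure. This is $A\oplus A'$, and the same holds for $B$ and $B'$.
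\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:improve}}

\begin{proof}
Write $\eps=\eps_F(E)$, $E_2=\frac{E+E}2$ and $E_4=\frac{E_2+E_2}2$, so that $E\subset E_2\subset E_4\subset F$. By Proposition~\ref{prop:sum}, the pair $(E_2,E_2)$ has load at most $(1+\eta)^2$. For a weight $w$, the functions $p=q=r=w$ satisfy \eqref{eq:rpq}. Hence $\int_{E_4}w\le(1+\eta)^2\int_{E_2}w\le(1+\eta)^3\int_Ew$, and
\begin{equation}\label{eq:excess}
\int_{E_4\setminus E}w\le7\eta\int_Fw\qquad\text{for every weight $w$ on $F$.}
\end{equation}

Fix a weight $w$, and let $Z$ be a random point of $F$ with density proportional to $w$. Given $Z=z$, choose $(X_1,\dots,X_4)$ uniformly from
$$\Omega_z=\{(x_1,\dots,x_4)\in F^4:x_1+\dots+x_4=4z\}.$$
This is a bounded open convex subset of an affine space of dimension $3n$. Its volume is a constant multiple of $g(z)=(\mathbf 1_F*\mathbf 1_F*\mathbf 1_F*\mathbf 1_F)(4z)$, which is positive and log-concave on $F$. The joint density of $(X_1,\dots,X_4)$ on $F^4$ is therefore proportional to
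$$\frac wg\Big(\frac{x_1+\dots+x_4}4\Big),$$
which is log-convex. So, almost surely, the conditional density of each $X_i$ given the other three is a weight on $F$. The definition of $\eps$ and \eqref{eq:excess} give
\begin{equation}\label{eq:two}
\PP(X_i\notin E\text{ and }X_j\notin E)\le\eps^2\quad(i\ne j),\qquad\PP(X_i\in E_2\setminus E)\le7\eta.
\end{equation}
Let $\mathcal B$ be the event that at least two of the $X_i$ lie outside $E$, or that some $X_i$ lies in $E_2\setminus E$. By \eqref{eq:two}, $\PP(\mathcal B)\le6\eps^2+28\eta$.

Now fix $z\in F\setminus E_4$, and consider the open subsets
$$U_1=\{x_1\in E\},\qquad U_2=\{x_2\in E\},\qquad U_3=\{x_3\in E\text{ and }x_4\in E\}$$
of $\Omega_z$. They have no common point, because $z\notin E_4$. Thus some $X_i$ lies outside $E$, and by symmetry $\PP(X_i\notin E\mid Z=z)\ge1/4$ for every $i$. Hence Lemma~\ref{lem:three} applies. A point in at most one of the $U_i$ has two coordinates outside $E$. A point of $\frac{U_i+U_i}2\setminus U_i$ has a coordinate in $E_2\setminus E$. Therefore $\PP(\mathcal B\mid Z=z)\ge c_0$.

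It follows that $c_0\PP(Z\notin E_4)\le6\eps^2+28\eta$. Using \eqref{eq:excess} once more,
$$\PP(Z\notin E)\le7\eta+c_0^{-1}(6\eps^2+28\eta).$$
Taking the supremum over $w$ proves the proposition.
\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:threshold}}

\begin{proof}
Let $\eta_0=1/(8C_0^2)$ and $F=\co(D)$. For $s\in(0,1)$, let $D_s=(1-s)D+sF$. By Lemma~\ref{lem:basic} and Proposition~\ref{prop:sum}, the pair $(D_s,D_s)$ has load at most $1+\eta_0$. So $\eps(s)=\eps_F(D_s)$ satisfies
$$\eps(s)\le C_0\eps(s)^2+\frac1{8C_0}$$
by Proposition~\ref{prop:improve}. This excludes the value $\eps(s)=1/(2C_0)$. By Lemma~\ref{lem:cont}, $\eps(s)<1/(2C_0)\le1/2$ for all $s\in(0,1)$. The constant weight gives $|D_s|\ge|F|/2$. As $s\downarrow0$, the sets $D_s$ decrease to a subset of $\overline D$, so $|\overline D|\ge|F|/2$.
\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:convex}}

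\begin{proof}
We may assume that $n\ge2$ and that $n\delta$ is smaller than an absolute constant. Let $M_s=(1-s)K+sL$ and $\phi(s)=\log|M_s|$. Let $b(s)$ be the centroid of $M_s$, and put $K_s=M_s-b(s)$. Write $h_s$ and $S_s$ for the support function and the surface area measure of $K_s$. Both $|M_s|$ and $|M_s|b(s)$ are polynomials in $s$, so $\phi$ and
$$h_s=(1-s)h_K+sh_L-\langle b(s),\cdot\rangle$$
are smooth in $s$. The function $\phi$ is concave and vanishes at $0$ and $1$, and $\phi(1/2)\le\delta$. Hence $0\le\phi\le2\delta$ and $\phi'(1/3)-\phi'(2/3)\le12\delta$.

Apply Theorem~\ref{thm:LSX} to $(K_s,K_{s+\tau})$ and to $(K_s,K_{s-\tau})$. Add the two inequalities, divide by $\tau^2$, and let $\tau\to0$. With dots denoting derivatives in $s$, this gives
$$\frac1{|K_s|}\int\Big(\ddot h_s-\frac{\dot h_s^2}{h_s}\Big)dS_s\ge\phi''(s).$$
The function $\ddot h_s$ is linear, so its integral vanishes. As $\int h_s\,dS_s=n|K_s|$, Cauchy--Schwarz yields
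$$\int|\dot h_s|\,dS_s\le|K_s|\sqrt{-n\phi''(s)}.$$

For $\gamma>0$ and small $|\tau|$, both $K_s$ and $K_{s+\tau}$ lie between the Wulff shapes of the two functions $h_s\pm|\tau|(|\dot h_s|+\gamma)$. Aleksandrov's formula for the first variation of the volume of a Wulff shape \cite[Section 7.5]{Schneider} then gives
$$\limsup_{\tau\to0}\frac{|K_{s+\tau}\triangle K_s|}{|\tau|}\le2\int|\dot h_s|\,dS_s.$$
Integrating over $[1/3,2/3]$ and using Cauchy--Schwarz again, we find
$$\alpha:=|K_{1/3}\triangle K_{2/3}|\le2e^{2\delta}\sqrt n\,\Big(\frac{\phi'(1/3)-\phi'(2/3)}3\Big)^{1/2}\le C\sqrt{n\delta}\le1.$$

Translate $L$ so that $b(1/3)=b(2/3)$. Then $|M_{1/3}\triangle M_{2/3}|=\alpha$. The midpoint set of $K\cup M_{2/3}$ and $M_{2/3}$ is $M_{1/3}\cup M_{2/3}$, so Brunn--Minkowski gives
$$|K\cup M_{2/3}|\,|M_{2/3}|\le|M_{1/3}\cup M_{2/3}|^2\le(|M_{2/3}|+\alpha)^2.$$
Since $|M_{2/3}|\ge1$, we get $|K\setminus M_{2/3}|\le3\alpha$. In the same way $|L\setminus M_{1/3}|\le3\alpha$. Thus $|K\cup L|\le e^{2\delta}+7\alpha$, and $|K\triangle L|=2(|K\cup L|-1)\le C\sqrt{n\delta}$.
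\end{proof}

\subsection{Proofs of lemmas}

\subsubsection{Proof of Lemma~\ref{lem:basic}}

\begin{proof}
The first two claims in (1) are immediate. For the third, extend $p$ and $q$ by $+\infty$ on the deleted null sets, and extend $r$ by zero.

For (2), let $p,q,r$ satisfy \eqref{eq:rpq} for the product pair, and put
$$\bar p(a')=\int_Ap(a,a')\,da,\qquad\bar q(b')=\int_Bq(b,b')\,db,\qquad\bar r(z')=\int_{\frac{A+B}2}r(z,z')\,dz.$$
For each $a'\in A'$ and $b'\in B'$, the load of $(A,B)$ gives $\bar r(\frac{a'+b'}2)\le\Lambda\sqrt{\bar p(a')\bar q(b')}$. Now apply the load of $(A',B')$ to $\bar p$, $\bar q$ and $\bar r/\Lambda$.

Finally, for a convex set $F$, condition \eqref{eq:rpq} implies $r\le\sqrt{pq}$ on $\frac{F+F}2=F$, and we conclude by Cauchy--Schwarz.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:shadow}}

\begin{proof}
If $X$ is compact, then so is $\{x:|X_x|\ge1/j\}$. Hence $\pi A$ and $\pi B$ are admissible. By Lemma~\ref{lem:basic} we may delete the null fibres of $A$ and $B$, so that $A\subset\pi A\times\R$ and $B\subset\pi B\times\R$. Put $M=\frac{A+B}2$. Then $M$ lies above $\frac{\pi A+\pi B}2$, and all its fibres above that set have positive measure.

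Define the depth of a point $(x,s)\in A$ by
$$d_A(x,s)=|A_x\cap[s,\infty)|,$$
and define $d_B$ and $d_M$ in the same way. Let $a=(x,s)\in A$ and $b=(y,s')\in B$. The one-dimensional Brunn--Minkowski inequality for the nonempty sets $A_x\cap[s,\infty)$ and $B_y\cap[s',\infty)$ gives
\begin{equation}\label{eq:depth}
d_M\Big(\frac{a+b}2\Big)\ge\frac{d_A(a)+d_B(b)}2.
\end{equation}

Let $p,q,r$ satisfy \eqref{eq:rpq} for $(\pi A,\pi B)$. For $\tau>0$, define functions on $A$, $B$ and $M$ by
$$\tilde p(x,s)=p(x)\,\tau e^{-\tau d_A(x,s)},\quad\tilde q(y,s)=q(y)\,\tau e^{-\tau d_B(y,s)},\quad\tilde r(z,s)=r(z)\,\tau e^{-\tau d_M(z,s)}.$$
By \eqref{eq:depth}, they satisfy \eqref{eq:rpq} for $(A,B)$. The map $d_A(x,\cdot)$ sends Lebesgue measure on $A_x$ to Lebesgue measure on $[0,|A_x|]$, so
$$\int_{A_x}\tau e^{-\tau d_A(x,s)}\,ds=1-e^{-\tau|A_x|}.$$
The same identity holds for $B$ and $M$. The load of $(A,B)$ therefore gives
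$$\int_{\frac{\pi A+\pi B}2}r(z)\big(1-e^{-\tau|M_z|}\big)\,dz\le\Lambda\Big(\int_{\pi A}p\int_{\pi B}q\Big)^{1/2}.$$
Let $\tau\to\infty$ and use monotone convergence.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:three}}

\begin{proof}
We first reduce to dimension at most four, by the bisection method of Lov\'asz and Simonovits \cite{LS} in the form with several constraints due to Fradelizi and Gu\'edon \cite{FG}.

Suppose that $\mu(N)<\gamma<1$. Choose an open set $N'\supset N$ with $\mu(N')<\gamma$. For a compact convex set $\Omega'\subset\Omega$, let $\mathcal P$ be the family of log-concave probability measures $\nu$ supported in $\Omega'$, possibly of lower dimension, such that
$$\nu(U_i)\le4/5\quad(i=1,2,3),\qquad\nu(N')\le\gamma.$$
If $\Omega'$ is large enough, then $\mathcal P$ contains the uniform measure on $\Omega'$. Log-concavity and upper bounds on open sets are preserved by weak limits, so $\mathcal P$ is weakly compact. Choose $\nu\in\mathcal P$ minimizing $\iint|x-y|^2\,d\nu\,d\nu$. Let $d$ be the dimension of the affine hull of its support. On that affine hull, $\nu$ has a log-concave density \cite{Borell}.

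If $d\ge5$, the ham sandwich theorem gives a hyperplane that bisects $\nu$ and its restrictions to $U_1,U_2,U_3,N'$. Both normalized halves of $\nu$ belong to $\mathcal P$. Their barycenters differ, so one of them has smaller variance than $\nu$, a contradiction. If $d=0$, then $\nu$ is a point mass outside every $U_i$, hence in $N$, which is also impossible. Thus $1\le d\le4$.

Suppose now that the lemma fails. Apply the above with $\gamma\to0$ and restrict all sets to the resulting affine subspaces. Along a subsequence we obtain a fixed $d\le4$, log-concave probability measures $\nu_j$ with densities on $\R^d$, and sets $U_1^j,U_2^j,U_3^j,N^j\subset\R^d$ such that
\begin{itemize}
\item $\nu_j(U_i^j)\le4/5$ and $\nu_j(N^j)\to0$;
\item every point of $\operatorname{supp}\nu_j\setminus N^j$ lies in exactly two of the $U_i^j$;
\item $\frac12(U_i^j+U_i^j)\setminus U_i^j\subset N^j$.
\end{itemize}
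After affine maps, we may assume that each $\nu_j$ has mean zero and identity covariance. Along a further subsequence, the densities converge to a log-concave probability density $\rho$, in $L^1$ and locally uniformly in the interior of its support (see \cite{CS}). Fix a convex body $Q$ in this interior with $\int_Q\rho>9/10$.

For large $j$, the densities are bounded above and below on $Q$ by positive constants independent of $j$. Hence $|N^j\cap Q|\to0$, while $|Q\setminus U_i^j|$ is bounded away from zero. So is $|Q\cap U_i^j|$, since $U_i^j$ contains $Q\setminus(U_k^j\cup N^j)$ for $k\ne i$. By Theorem~\ref{thm:christ} and the Blaschke selection theorem, along a subsequence the sets $Q\cap U_i^j$ converge in measure to convex bodies $V_i\subset Q$. These satisfy
\begin{equation}\label{eq:three}
|Q\setminus V_i|>0,\qquad\mathbf 1_{V_1}+\mathbf 1_{V_2}+\mathbf 1_{V_3}=2\quad\text{a.e. in }Q.
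\end{equation}

Up to a null set, $Q\setminus V_1$ is the convex set $V_2\cap V_3$. By separation, $V_1$ is the intersection of $Q$ with a half-space, whose boundary $H_1$ meets the interior of $Q$. The same holds for $V_2$ and $V_3$, with hyperplanes $H_2$ and $H_3$. The sum in \eqref{eq:three} does not jump across $H_i$, so each of the three hyperplanes coincides with another one. Hence all three coincide. Two of the $V_i$ then omit the same side of this hyperplane, which contradicts \eqref{eq:three}.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:cont}}

\begin{proof}
By Carath\'eodory's theorem, each point of $F$ is a convex combination of points of $D$ in which some coefficient is at least $1/(n+1)$. So $D_s=F$ for $s\ge n/(n+1)$. Note also that $D_s$ increases with $s$.

Fix $0<s<s'<1$, and put $\theta=s/s'$ and $\lambda=(s'-s)/(1-s)$. We claim that for every convex set $K\subset F$,
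\begin{equation}\label{eq:kneser}
|D_{s'}\setminus K|\le\theta^{-n}|D_s\setminus K|+n\lambda|F\setminus K|.
\end{equation}
The sublevel sets of a weight $w$ are convex. Integrating \eqref{eq:kneser} over $K=\{w\le\tau\}$, $\tau>0$, gives $\int_{D_{s'}}w\le\theta^{-n}\int_{D_s}w+n\lambda\int_Fw$. Hence
$$0\le\eps_F(D_s)-\eps_F(D_{s'})\le\theta^{-n}-1+n\lambda,$$
which proves continuity.

To prove \eqref{eq:kneser}, we adapt Kneser's argument for parallel sets \cite{Kneser}. The set $D_{s'}$ is the union of the open sets $(1-s')a+s'F$ over $a\in D$. So it suffices to bound $|Y\setminus K|$, where $Y$ is such a union over a finite ordered set $P\subset D$. For $a,x\in F$, let
$$\omega_a(x)=\min\{\sigma\ge0:x\in(1-\sigma)a+\sigma\overline F\}.$$
For $x\in Y$, let $a(x)$ be the first point of $P$ minimizing $\omega_a(x)$, and put
$$Tx=a(x)+\theta\,(x-a(x)).$$
Write $a=a(x)$, $\sigma=\omega_a(x)<s'$, and $x=(1-\sigma)a+\sigma k$ with $k\in\overline F$. Then $\omega_a(Tx)=\theta\sigma<s$, so $Tx\in D_s$. Moreover,
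\begin{equation}\label{eq:ray}
x=(1-\lambda_x)Tx+\lambda_xk,\qquad\text{where}\quad\lambda_x=\frac{\sigma-\theta\sigma}{1-\theta\sigma}\le\lambda.
\end{equation}
By \eqref{eq:ray} and the convexity of $\overline F$, every $b\in P$ satisfies
$$1-\omega_b(x)\ge(1-\lambda_x)\big(1-\omega_b(Tx)\big),$$
with equality for $b=a$. So $\omega_b(Tx)\le\omega_a(Tx)$ implies $\omega_b(x)\le\omega_a(x)$, and the same holds with strict inequalities. It follows that $a$ is also the first minimizer for $Tx$. Therefore $T$ is injective, and it multiplies volumes by $\theta^n$.

The points $x\in Y$ with $Tx\notin K$ thus have measure at most $\theta^{-n}|D_s\setminus K|$. If $Tx\in K$, then \eqref{eq:ray} gives $x\in K_\lambda:=(1-\lambda)K+\lambda\overline F$. For nonempty $K$ we have $K\subset K_\lambda$, and the monotonicity of mixed volumes gives
$$|K_\lambda|\le(1-\lambda)^n|K|+\big(1-(1-\lambda)^n\big)|F|.$$
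Hence $|K_\lambda\setminus K|\le n\lambda|F\setminus K|$. This proves \eqref{eq:kneser}.
\end{proof}

\section{Putting it all together}

The next construction is the only place where $A$ and $B$ are exchanged. Let $A,B$ be compact, with $|A|=|B|=1$ and $|\frac{A+B}2|\le\kappa<\Lambda$. Take $A_0,B_0$ from Proposition~\ref{prop:trim}, let $A'\subset A_0$ and $B'\subset B_0$ be their sets of density points, and put
$$D=\tfrac12(A_0\oplus B_0)=\tfrac12(B_0\oplus A_0).$$
Then $D$ is open, and
\begin{equation}\label{eq:D}
|A'|=|B'|\ge\frac{\Lambda-\kappa}{\Lambda-1},\qquad\frac{A'+B'}2\subset D,\qquad|\overline D|\le\Big|\frac{A_0+B_0}2\Big|\le\Lambda|A'|.
\end{equation}
Proposition~\ref{prop:sum}, applied to the pairs $(A_0,B_0)$ and $(B_0,A_0)$, shows that
\begin{equation}\label{eq:DD}
(D,D)\text{ has load at most }\Lambda^2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:plunnecke}]
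Normalize $|A|=1$, and let $D^{(m)}=\frac1m(D+\dots+D)$ with $m$ summands. By \eqref{eq:DD} and Proposition~\ref{prop:sum}, the pair $(D^{(m)},D^{(m)})$ has load at most $\Lambda^{2m}$. Thus $|D^{(2m)}|\le\Lambda^{2m}|D^{(m)}|$. If $k$ is a power of two, iterating gives $|D^{(k)}|\le\Lambda^{2k-2}|D|$, and the theorem follows from \eqref{eq:D}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Lambda=\sqrt{1+\eta_0}$, with $\eta_0$ from Proposition~\ref{prop:threshold}, and let $\delta_0=(\Lambda-1)/2$. Given compact sets $A,B$ of volume one with $|\frac{A+B}2|\le1+\delta_0$, apply the construction above with $\kappa=1+\delta_0$. By \eqref{eq:D}, $|A'|=|B'|\ge1/2$. By \eqref{eq:D}, \eqref{eq:DD} and Proposition~\ref{prop:threshold},
$$\Big|\co\Big(\frac{A'+B'}2\Big)\Big|\le|\co(D)|\le2|\overline D|\le2\Lambda\le4.$$
This is the hypothesis of Proposition~\ref{prop:reduction}, with an absolute constant $\delta_0$.
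\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
Normalize $|A|=1$. We may assume that $\delta$ is smaller than an absolute constant, since otherwise any convex body of volume one will do. Take $K,L$ from Theorem~\ref{thm:main}. Shrink the larger of them about one of its points until $|K|=|L|$. This changes it by a set of measure at most $C\delta$ and does not enlarge $K+L$. So we still have
$$|A\triangle K|+|B\triangle L|\le C\delta,\qquad\Big|\frac{K+L}2\Big|\le(1+C\delta)|K|.$$
Proposition~\ref{prop:convex} gives $x$ with $|K\triangle(L+x)|\le C\sqrt{n\delta}$. Since $\delta\le\sqrt{n\delta}$, the triangle inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:PL}]
We may assume $\delta\le1/2$. By Lusin's theorem there are compact sets $S,T\subset\R^n$, on which $f$ and $g$ respectively are continuous and positive, with $\int_Sf=\int_Tg\ge1-\delta$. For $m\in\mathbb N$, define subsets of $\R^{n+m}$ by
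$$A=\bigcup_{x\in S}\{x\}\times[0,f(x)^{1/m}]^m,\qquad B=\bigcup_{y\in T}\{y\}\times[0,g(y)^{1/m}]^m.$$
Then $|A|=|B|\ge1-\delta$. If $m$ is large, then for all $x\in S$ and $y\in T$,
$$\Big(\frac{f(x)^{1/m}+g(y)^{1/m}}2\Big)^m\le(1+\delta)\sqrt{f(x)g(y)}\le(1+\delta)\,h\Big(\frac{x+y}2\Big).$$
Hence $|\frac{A+B}2|\le(1+\delta)^2\le(1+C\delta)|A|$. Let $K,L\subset\R^{n+m}$ be given by Theorem~\ref{thm:main}, whose constant does not depend on $m$. Let $f_0(x)$ and $g_0(x)$ be the volumes of their sections above $x\in\R^n$. These functions are log-concave, and by Fubini's theorem
$$\|f-f_0\|_{L^1}+\|g-g_0\|_{L^1}\le2\delta+|A\triangle K|+|B\triangle L|\le C\delta.\qedhere$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} B. Ammari and A. Figalli. Quantitative stability without optimizers: sharp Gaussian approximation for Brascamp--Lieb inequalities. arXiv:2612.02326, 2026.

\bibitem{BKL} P. Bizeul, B. Klartag, and J. Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474, 2026.

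\bibitem{Borell} C. Borell. Convex measures on locally convex spaces. \emph{Ark. Mat.} 12 (1974).

\bibitem{Christ} M. Christ. Near equality in the Brunn--Minkowski inequality. arXiv:1207.5062, 2012.

\bibitem{CS} M. Cule and R. Samworth. Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density. \emph{Electron. J. Stat.} 4 (2010).

\bibitem{Dar} S. Dar. A Brunn--Minkowski-type inequality. \emph{Geom. Dedicata} 77 (1999).

\bibitem{DEFFL} J. Dolbeault, M. J. Esteban, A. Figalli, R. L. Frank, and M. Loss. Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence. \emph{Camb. J. Math.} 13 (2025).

\bibitem{EK} R. Eldan and B. Klartag. Dimensionality and the stability of the Brunn--Minkowski inequality. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 13 (2014).

\bibitem{FvHT23} A. Figalli, P. van Hintum, and M. Tiba. Sharp quantitative stability of the Brunn--Minkowski inequality. arXiv:2310.20643, 2023.

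\bibitem{FvHT24} A. Figalli, P. van Hintum, and M. Tiba. Sharp stability of the Brunn--Minkowski inequality via optimal mass transportation. arXiv preprint, July 2024.

\bibitem{FvHT25} A. Figalli, P. van Hintum, and M. Tiba. Sharp quantitative stability for the Pr\'ekopa--Leindler and Borell--Brascamp--Lieb inequalities. arXiv:2501.04656, 2025.

\bibitem{FJ} A. Figalli and D. Jerison. Quantitative stability for the Brunn--Minkowski inequality. \emph{Adv. Math.} 314 (2017).

\bibitem{FMP09} A. Figalli, F. Maggi, and A. Pratelli. A refined Brunn--Minkowski inequality for convex sets. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009).

\bibitem{FMP10} A. Figalli, F. Maggi, and A. Pratelli. A mass transportation approach to quantitative isoperimetric inequalities. \emph{Invent. Math.} 182 (2010).

\bibitem{FG} M. Fradelizi and O. Gu\'edon. A generalized localization theorem and geometric inequalities for convex bodies. \emph{Adv. Math.} 204 (2006).

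\bibitem{vHST} P. van Hintum, H. Spink, and M. Tiba. Sharp stability of Brunn--Minkowski for homothetic regions. \emph{J. Eur. Math. Soc.} 24 (2022).

\bibitem{Kneser} M. Kneser. \"Uber den Rand von Parallelk\"orpern. \emph{Math. Nachr.} 5 (1951).

\bibitem{KM} A. V. Kolesnikov and E. Milman. Local $L^p$-Brunn--Minkowski inequalities for $p<1$. \emph{Mem. Amer. Math. Soc.} 277 (2022).

\bibitem{LSX} Y. Liu, Q. Sun, and G. Xiong. The centered logarithmic Brunn--Minkowski inequality. arXiv:2610.10152, 2026.

\bibitem{LS} L. Lov\'asz and M. Simonovits. Random walks in a convex body and an improved volume algorithm. \emph{Random Structures Algorithms} 4 (1993).

\bibitem{MR} J. M. Machado and J. P. G. Ramos. A height transportation approach to the quantitative Pr\'ekopa--Leindler inequality. arXiv:2611.03295, 2026.

\bibitem{OpenAI} OpenAI. The logarithmic Brunn--Minkowski conjecture. Preprint, github.com/openai/math, September 2026.

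\bibitem{Petridis} G. Petridis. New proofs of Pl\"unnecke-type estimates for product sets in groups. \emph{Combinatorica} 32 (2012).

\bibitem{Schneider} R. Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory}, second edition. Cambridge University Press, 2014.

\bibitem{Segal} A. Segal. Remark on stability of Brunn--Minkowski and isoperimetric inequalities for convex bodies. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2050, Springer, 2012.

\end{thebibliography}

\end{document}
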